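\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\II}{\mathcal I}
\newcommand{\GG}{\mathcal G}
\newcommand{\KK}{\mathcal K}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\meas}{\operatorname{meas}}

\begin{document}

\title[Poisson correlations for the equilateral triangle]{Poisson correlations in the Robin spectrum of the equilateral triangle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a fixed Robin parameter $\sigma$, the spectrum of the equilateral triangle consists of tight arithmetic clusters. Rudnick and Wigman asked about the spacings when $\sigma$ grows with the eigenvalue $\lambda$.

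We show that for $\sigma=\beta\sqrt\lambda$ the pair correlation of the desymmetrized spectrum is Poissonian for every $\beta>0$, with a power saving and with no Diophantine condition. Our asymptotic formula is uniform in $\beta$ and exhibits two sharp transitions, at $\sigma\asymp(\lambda L)^{1/3}$ and at $\sigma\asymp(\lambda^3/L)^{1/5}$, where $L=\log\lambda\log\log\lambda$. The pair correlation is Poissonian precisely between them. We prove the same transitions when $\sigma$ is large but constant over the spectral window. In that case the range between them is covered after a short average over $\sigma$.
\end{abstract}

\maketitle

\section{Introduction}

Berry and Tabor \cite{BT} conjectured that the eigenvalues of a typical integrable system have the local statistics of a Poisson process. The equilateral triangle with Dirichlet or Neumann conditions is a standard exception, because its eigenvalues are proportional to integers $m^2+mn+n^2$ and are highly degenerate. In this paper we show that Poisson correlations appear on the way from one of these boundary conditions to the other, and we determine where they appear.

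Let $T$ be the equilateral triangle of side $4\pi/3$, and consider the Robin problem
\[
\Delta F+\lambda F=0\ \text{ on } T,\qquad \frac{\partial F}{\partial n}+\sigma F=0\ \text{ on }\partial T,
\]
with $\sigma>0$. It was solved by McCartin \cite{McC}, and we use the form of his solution given in \cite[\S 3]{RW}. For integers $m,n\ge0$ put $(m_1,m_2,m_3)=(m,n,-m-n)$. There are unique $M_1,M_2,-M_3\in[0,\pi/2)$ such that
\begin{equation}\label{secular}
\mu_j\tan M_j=\frac{2\sigma}{\sqrt3},\qquad \mu_j=m_j+\frac{2M_j-M_i-M_k}{\pi}
\end{equation}
for $\{i,j,k\}=\{1,2,3\}$, and the eigenvalues are
\[
\Lambda_{m,n}(\sigma)=\mu_1^2+\mu_1\mu_2+\mu_2^2 .
\]
Those with $m\le n$ form the \emph{desymmetrized} spectrum, which has density
\[
\rho=\frac{\pi}{6\sqrt3}.
\]

Rudnick and Wigman \cite[Theorem 1.4]{RW} proved that for fixed $\sigma$ the spacing distribution remains a delta function at the origin. They raised the problem of the spacings when $\sigma$ grows with the eigenvalue, referring to the work of Sieber, Primack, Smilansky, Ussishkin and Schanz \cite{SS} and of Berry and Dennis \cite{BD}. We study the eigenvalues in a window $[X,2X]$, $X\to\infty$, in two versions of this problem.
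\begin{itemize}
\item In the \emph{scaled problem}, $\sigma=\beta\sqrt\lambda$. This is the scaling in which the phase acquired by a reflected wave does not depend on the energy. The desymmetrized spectrum consists of the positive solutions of $\lambda=\Lambda_{m,n}(\beta\sqrt\lambda)$ with $m\le n$.\footnote{There is exactly one for each $(m,n)$, since first order perturbation theory gives $0\le\sigma\Lambda_{m,n}'(\sigma)\le\Lambda_{m,n}(\sigma)$.}
\item In the \emph{constant problem}, $\sigma$ does not depend on $\lambda$.
\end{itemize}
We allow $\beta$, respectively $\sigma$, to depend on $X$ in an arbitrary way, so that both versions include every rate of growth. Write $\lambda_1\le\lambda_2\le\cdots$ for the desymmetrized spectrum, and for a bounded interval $J$ of length $|J|>0$ set
\[
\RR_X(J)=\frac1{\rho X}\#\{i\ne j:\ \lambda_i\in[X,2X],\ \rho(\lambda_i-\lambda_j)\in J\}.
\]
The pair correlation is \emph{Poissonian} if $\RR_X(J)\to|J|$ for every $J$.

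\begin{thm}\label{thm:fixed}
There is an absolute constant $c>0$ such that in the scaled problem, for every fixed $\beta>0$,
\[
\RR_X(J)=|J|+O_{\beta,J}(X^{-c}).
\]
\end{thm}

In particular, every limiting distribution of the normalized nearest neighbour gaps has a density bounded by $1$, so nothing is left of the delta function.

Earlier results of this kind require a generic parameter. Poissonian pair correlation was proved by Sarnak \cite{Sar} for almost all flat tori, and by Eskin, Margulis and Mozes \cite{EMM} under a Diophantine condition. See \cite{LMW} for a rate, \cite{KMW} for three-dimensional boxes, and \cite{RWrect} for Diophantine rectangles with a fixed Robin parameter. The closest result to ours is that of Marklof \cite{Mar}, who treated the values $|v-\zeta|^2$, $v\in\Z^2$, for a constant Diophantine shift $\zeta$. It was made effective by Str\"ombergsson and Vishe \cite{SV}, and was recently applied by Lutsko \cite{Lut} to shifts of the form $m^2+mn+n^2$. In our problem the shift depends on the direction of $v$, and its curvature takes over the role of the Diophantine condition. Curvature plays a similar role in the work of Elkies and McMullen \cite{EM} and of Browning and Vinogradov \cite{BV} on $\sqrt n$ modulo one.

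We next describe the passage to the Neumann and Dirichlet limits. It is governed by one quantity $H$, defined in both problems by
\begin{equation}\label{defH}
\frac1H=\frac1X\int_X^{2X}\Big(\frac{\lambda}{\sigma^3}+160\,\frac{\sigma^5}{\lambda^3}\Big)d\lambda .
\end{equation}
It measures the width of the cluster into which a degenerate eigenvalue splits. If $\sigma\asymp X^a$, then $H\asymp\min(X^{3a-1},X^{3-5a})$.

\begin{thm}\label{thm:main}
In the scaled problem, as $X\to\infty$ and $H\to\infty$ we have, uniformly in $\beta$,
\begin{equation}\label{main}
\RR_X(J)\sim|J|\Big(1+\frac{\sqrt3}{4\pi^3}\,\frac{\log X\log H}{H}\Big).
\end{equation}
\end{thm}

For slightly smaller values of $H$ the conclusion of \cite{RW} persists.

\begin{thm}\label{thm:delta}
In either problem, suppose that $H\le(\log X)^{a}$ for a fixed $a<\log2$. Then for every fixed $x>0$, only $o(X)$ of the eigenvalues $\lambda_i\in[X,2X]$ satisfy $\lambda_{i+1}-\lambda_i>x$.
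\end{thm}

A delta function in the spacing distribution rules out Poissonian pair correlation. The last two theorems therefore give an exact criterion.

\begin{cor}\label{cor:iff}
Put $L=\log X\log\log X$ and $\sigma_X=\beta\sqrt X$. The pair correlation in the scaled problem is Poissonian if and only if
\[
\frac{\sigma_X}{(XL)^{1/3}}\to\infty\qquad\text{and}\qquad\frac{\sigma_X}{(X^3/L)^{1/5}}\to0 .
\]
In particular, for $\sigma_X\asymp X^a$ it is Poissonian when $1/3<a<3/5$, and for all other $a$ the spacing distribution is a delta function at the origin.
\end{cor}

The constant problem has the same transitions.

\begin{thm}\label{thm:const}
There are absolute constants $\eta,c>0$ such that the following hold in the constant problem.
\begin{enumerate}
\item Formula \eqref{main} holds whenever $H\to\infty$ and $H\le X^\eta$.
\item If $H\ge X^\eta$ at $\sigma=\Sigma$, and $\Sigma H^{-c}\le D\le\Sigma$, then
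\[
\frac1D\int_\Sigma^{\Sigma+D}\RR_X(J)\,d\sigma=|J|+O_J(H^{-c}).
\]
\end{enumerate}
\end{thm}

We do not know how to remove the average in (2). Nor do we prove that the spacing distribution is exponential, which would require information on correlations of higher order.

For the proofs, we write the spectrum as a perturbation of the norms of Eisenstein integers (\S\ref{sec:back}). When $H$ is at most a small power of $X$, close pairs of eigenvalues can be counted directly, and the second term in \eqref{main} comes from pairs within one cluster (\S\ref{sec:trans}). For larger $H$ we apply Poisson summation. This leads to pairs of periodic orbits of nearly equal length, weighted by phases that oscillate too rapidly for a direct count. We cut the quadric containing these pairs into boxes on which the phases are linear, and apply Kloosterman's circle method in each box. The curvature of the phase shift then shows that few boxes give a large contribution (\S\ref{sec:bulk}). Boxes of this kind are familiar from the counting of rational points near curves, see Elkies \cite{Elk}.

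\section{Background on the equilateral triangle}\label{sec:back}

Throughout, $R=\sqrt X$, $e(z)=e^{2\pi iz}$, $\ip zw=\operatorname{Re}(z\bar w)$, and $\OO=\Z[e^{i\pi/3}]$. The lattice $\OO$ has covolume $\sqrt3/2$, and an integer $n\ge1$ is the norm of $O(n^{o(1)})$ of its elements. All eigenvalues considered lie in $[X/2,3X]$.

\subsection{Eigenvalues and lattice points}
Define unit vectors $e_1,e_2,e_3\in\C$ by
\[
u_j(\theta):=\ip{e^{i\theta}}{e_j}=\sin\big(\theta+2\pi(j-1)/3\big),
\]
and put
\[
v=n+me^{i\pi/3},\qquad xe^{i\theta}=\mu_2+\mu_1e^{i\pi/3},\qquad t=\sigma/x .
\]
Then $\lambda=x^2$, $m_j=\frac2{\sqrt3}\ip v{e_j}$, $\mu_j=\frac2{\sqrt3}xu_j$ and $\tan M_j=t/u_j$. The system \eqref{secular} becomes
\begin{equation}\label{lattice}
v=xe^{i\theta}+\zeta(\theta),\qquad \zeta(\theta)=-\frac{\sqrt3}\pi\sum_j\arctan\Big(\frac t{u_j}\Big)e_j .
\end{equation}
In the scaled problem $t=\beta$ does not depend on $x$.

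The desymmetrized spectrum corresponds exactly to the solutions of \eqref{lattice} with $v\in\OO$ and $0<\theta\le\pi/6$. Indeed, $n-m=\mu_2-\mu_1+3(M_1-M_2)/\pi$ has the sign of $\mu_2-\mu_1$, and $M_2+M_3>0$ gives $m>-1$. We call $v$ the label and $\theta$ the angle of the eigenvalue.

We say that we are on the \emph{Neumann side} if $t\le1$ at $\lambda=X$, and on the \emph{Dirichlet side} otherwise. On the Dirichlet side we add $1+e^{i\pi/3}$ to all labels, which replaces $\zeta$ by
\[
\zeta(\theta)=\frac{\sqrt3}\pi\sum_j\arctan\Big(\frac{u_j}t\Big)e_j .
\]
On both sides $\zeta'=\frac{\sqrt3}{\pi}\sum_j tu_j'(t^2+u_j^2)^{-1}e_j$, where primes denote derivatives in $\theta$. Set $f(\theta)=\ip{\zeta(\theta)}{e^{i\theta}}$. Then
\begin{equation}\label{basic}
\zeta\ll1,\qquad\zeta'\ll1/t,\qquad\ip{\zeta'}{e^{i\theta}}\ll1,\qquad f,f'\ll1,
\end{equation}
and
\begin{equation}\label{norm}
|v|^2=\lambda+2xf(\theta)+|\zeta|^2 .
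\end{equation}
In particular $|v|=x+O(1)$ and $\arg v=\theta+O(1/R)$, so there are $\rho X+O(R)$ eigenvalues in $[X,2X]$. Note also that
\begin{equation}\label{sizeH}
H\asymp R\min(t^3,t^{-5})\le R .
\end{equation}

\subsection{The splitting of the clusters}
Put
\[
\big(A(\lambda),b(\theta)\big)=
\begin{cases}
\big(\sigma^3/\lambda,\ \sin^{-2}3\theta\big)&\text{on the Neumann side},\\
\big(\lambda^3/(80\sigma^5),\ \sin^23\theta\big)&\text{on the Dirichlet side}.
\end{cases}
\]
Thus $A\asymp H$.

\begin{lem}\label{lem:split}
Suppose that $H\le X^{1/100}$, and on the Neumann side that $\theta\ge X^{-1/100}$. In either problem there is a function $\Psi$ with $\Psi'=1+O(1/R)$ such that
\[
\rho\Psi(\lambda)=\rho|v|^2-A(|v|^2)\,b(\arg v)+O(X^{-1/8}).
\]
\end{lem}

\begin{proof}
On the Neumann side we expand the arctangent and use $\sum u_j^{-2}=9/\sin^23\theta$. This gives
\[
2\rho xf=-\sigma+A(\lambda)b(\theta)+O(Ht^2\theta^{-4}),\qquad|\zeta|^2\ll t^2\theta^{-2},
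\]
and we take $\Psi=\lambda-\sigma/\rho$. On the Dirichlet side we use
\[
\sum u_j^2=\frac32,\qquad\sum u_j^4=\frac98,\qquad\sum u_j^6=\frac{27+6\sin^23\theta}{32}.
\]
For a fixed polynomial $p$ this gives
\[
2\rho xf=2\rho x\,p(1/t)+A(\lambda)b(\theta)+O(Ht^{-2}),\qquad|\zeta|^2\ll t^{-2},
\]
and we take $\Psi=\lambda+2x\,p(1/t)$. Insert these expansions in \eqref{norm}. By \eqref{sizeH} the errors are $O(X^{-1/8})$, as is the effect of replacing $(\lambda,\theta)$ by $(|v|^2,\arg v)$ in $A$ and $b$.
\end{proof}

The exponent $3/5$ arises because $\sum u_j^4$ does not depend on $\theta$.

\subsection{The curvature of the phase shift}
For fixed $t$ let $\kappa=f+f''$. This function would vanish if $\zeta$ were constant.

\begin{lem}\label{lem:curv}
For all $t>0$ and $\theta\in(0,\pi/6)$,
\[
-\kappa'(\theta)\gg\frac HR\sin6\theta,\qquad \kappa^{(n)}(\theta)\ll_n\frac HR\,\theta^{-n-5}\quad(n\ge1).
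\]
\end{lem}

\begin{proof}
Put $\tau=t^2$, $y=\sin^23\theta$ and $S_k=\sum_j(\tau+u_j^2)^{-k}$. Since $u_j''=-u_j$ and $u_j'^2=1-u_j^2$, differentiation gives
\[
\frac\pi{\sqrt3}\kappa=2t^3(1+\tau)S_2-t^3S_1-3t .
\]
We have $16\prod_j(\tau+u_j^2)=E:=\tau(4\tau+3)^2+y$. Hence $S_1=\partial_\tau\log E$ and $S_2=-\partial_\tau S_1$. Substituting, we find
\[
\frac\pi{\sqrt3}\frac{d\kappa}{dy}=-t^3\,\frac{c_2-c_1y}{E^3},
\]
where
\begin{align*}
c_1&=240\tau^2+336\tau+105,\\
c_2&=(4\tau+3)^2(336\tau^3+528\tau^2+219\tau+36).
\end{align*}
Now $c_2\ge3c_1$, $c_2\asymp(1+t)^{10}$ and $t^6+y\ll E\ll(1+t)^6$. Both claims follow from \eqref{sizeH}.
\end{proof}

\section{Spacings for small $H$: Proof of Theorem \ref{thm:delta}}

\begin{proof}
Fix $a<a'<\log2$, where we may assume $a>0$. A prime $p\equiv1\bmod3$ divides $|v|^2$ for a proportion $2/p-1/p^2$ of all $v\in\OO$. By Tur\'an's variance argument, all but $o(X)$ of the labels have $(1+o(1))\log\log X$ such prime factors. The norm of such a label has at least $(\log X)^{a'}$ representations, and there are only $O(X(\log X)^{-a'})$ norms with this property.

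Fix $\delta>0$, and discard also the $O(\delta X)$ eigenvalues with $\theta<\delta$. By Lemma \ref{lem:split}, the remaining eigenvalues lie in $O(X(\log X)^{-a'})$ intervals of length $O_\delta(1+H)$. Each interval contains $O_{\delta,x}(1+H)$ eigenvalues that are followed by a gap larger than $x$. The total number of such gaps is therefore $O(\delta X)+o(X)$, and $\delta$ is arbitrary.
\end{proof}

\section{Pair correlation: overview of the proofs of Theorems \ref{thm:fixed}, \ref{thm:main} and \ref{thm:const}}\label{sec:overview}

\subsection{Notation}
From now on $H\ge1$. We use a parameter $P$ lying between two small fixed positive powers of $R$, so that $R^{o(1)}\ll P$. The letter $C$ denotes absolute constants, which may change from line to line. A quantity is \emph{negligible} if it is $O_N(R^{-N})$ for all $N$.

A smooth function is \emph{regular} if its derivatives of order $n\ge0$ are $O_n(P^{C(n+1)})$. A \emph{regular weight} is a regular function supported in the ball of radius $P^C$ about the origin. Put
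\[
\II_P=\Big[\frac1P,\frac\pi6-\frac1P\Big],\qquad
\GG_P=\Big\{(\theta,\theta')\in\II_P^2:\ |\theta-\theta'|\ge\frac1P\Big\}.
\]
Two eigenvalues form a \emph{close pair} if they differ by at most $K_0$. Here $K_0$ is any fixed constant, on which implied constants may depend.

\subsection{Key propositions}
The first proposition treats the transitions.

\begin{prop}\label{prop:trans}
Let $\delta>0$ be a sufficiently small absolute constant and $P\asymp R^\delta$. Suppose that $H\to\infty$ and $H\le R^{\delta/2}$. In either problem, the contribution to $\RR_X(J)$ of the pairs with both angles in $\II_P$ is asymptotic to the right hand side of \eqref{main}.
\end{prop}

The second treats the range between the transitions.

\begin{prop}\label{prop:bulk}
Consider the scaled problem with $H\gg X^\eta$, where $\eta>0$ is fixed. Let $P\asymp H^{\delta'}$, where $\delta'>0$ is a sufficiently small absolute constant. If $\Phi$ is a regular function supported in $[3/4,3/2]\times[-K_0,K_0]\times\GG_P$, then
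\[
\sum\Phi\Big(\frac xR,R(x'-x),\theta,\theta'\Big)=\frac43X\int\Phi(r,\tau,\theta,\theta')\,r^2\,dr\,d\tau\,d\theta\,d\theta'+O\Big(\frac XP\Big),
\]
the sum being over pairs of eigenvalues $x^2,x'^2$ with angles $\theta,\theta'$.
\end{prop}

The third bounds the pairs left out by the first two.

\begin{prop}\label{prop:exc}
Let $P\le R^{1/4}$.
\begin{enumerate}
\item In the scaled problem, there are $O(X^{1+o(1)}/P)$ close pairs with distinct labels and $(\theta,\theta')\notin\GG_P$.
\item In the constant problem with $H\le X^{1/100}$, there are $O(X^{1+o(1)}H/P)$ close pairs with both angles outside $\II_P$, equal labels being allowed.
\end{enumerate}
\end{prop}

\subsection{Proof of the theorems assuming Propositions \ref{prop:trans}--\ref{prop:exc}}
Take $\eta=\delta/4$, with $\delta$ as in Proposition \ref{prop:trans}.

\begin{proof}[Proof of Theorems \ref{thm:fixed} and \ref{thm:main}]
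If $H\le X^\eta$, then \eqref{main} follows from Propositions \ref{prop:trans} and \ref{prop:exc}(1).

Suppose that $H\gg X^\eta$, and let $I\subseteq[X,2X]$ be an interval. In the variables of Proposition \ref{prop:bulk} we have $\lambda=Xr^2$ and $\lambda'-\lambda=2r\tau+O(1/X)$. Approximate the conditions $\lambda\in I$, $\rho(\lambda-\lambda')\in J$ and $(\theta,\theta')\in\GG_{P/2}$ from above and below by regular functions, whose integrals differ by $O(1/P)$. Since $\frac43(\pi/6)^2=4\rho^2$, Propositions \ref{prop:bulk} and \ref{prop:exc}(1) give
\begin{equation}\label{power}
\#\{i\ne j:\ \lambda_i\in I,\ \rho(\lambda_i-\lambda_j)\in J\}=\rho|I||J|+O(XH^{-2c})
\end{equation}
with an absolute $c>0$, uniformly for $J$ in a bounded set. This completes the proof of Theorem \ref{thm:main}. For fixed $\beta$ we have $H\asymp\sqrt X$, and Theorem \ref{thm:fixed} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:const}]
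For two sets of eigenvalues, let $\mathcal N(\mathcal A,\mathcal B)$ be the number of close pairs in $\mathcal A\times\mathcal B$. Cutting the line into short intervals and applying Cauchy--Schwarz gives
\begin{equation}\label{CS}
\mathcal N(\mathcal A,\mathcal B)^2\ll\mathcal N(\mathcal A,\mathcal A)\,\mathcal N(\mathcal B,\mathcal B).
\end{equation}
Let $P=R^\delta$, let $\mathcal B$ consist of the eigenvalues with angle in $\II_P$, and let $\mathcal A$ be the rest. Proposition \ref{prop:exc}(2) gives $\mathcal N(\mathcal A,\mathcal A)\ll X^{1+o(1)}P^{-1/2}$, and Proposition \ref{prop:trans} gives $\mathcal N(\mathcal B,\mathcal B)\ll X\log X$. So only $o(X)$ close pairs involve $\mathcal A$, and (1) follows from Proposition \ref{prop:trans}.

For (2), note that for constant $\sigma$ the map $xe^{i\theta}\mapsto v$ in \eqref{lattice} has derivative $\mathrm{Id}+O(1/\sigma)$, while $\sigma\partial_\sigma\zeta\ll1$. Hence the eigenvalue $\Lambda_v(\sigma)$ with label $v$ satisfies $\sigma\Lambda_v'/\Lambda_v\ll1/R$.

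Let $\lambda_v(\beta)$ be the corresponding eigenvalue of the scaled problem. In the contribution of a pair $(v,w)$ to the integral, substitute $\sigma=\beta\sqrt{\lambda_v(\beta)}$. Then $\Lambda_v(\sigma)=\lambda_v(\beta)$ and $d\sigma=(1+O(1/R))\sqrt{\lambda_v}\,d\beta$. The function $y\mapsto y-\Lambda_w(\beta\sqrt y)$ has derivative $1+O(1/R)$ and vanishes at $\lambda_w(\beta)$, so
\[
\Lambda_v(\sigma)-\Lambda_w(\sigma)=\big(1+O(1/R)\big)\big(\lambda_v(\beta)-\lambda_w(\beta)\big).
\]
Only $\beta\asymp\Sigma/R$ occur, and for each of them $\lambda_v$ is restricted to the interval
\[
I_\beta=\{\lambda\in[X,2X]:\ \Sigma\le\beta\sqrt\lambda\le\Sigma+D\}.
\]
By \eqref{power} and partial summation,
\[
\rho X\int_\Sigma^{\Sigma+D}\RR_X(J)\,d\sigma=\rho|J|\int\!\!\int_{I_\beta}\sqrt\lambda\,d\lambda\,d\beta+O(X\Sigma H^{-2c}).
\]
The double integral equals $XD$, which proves (2).
\end{proof}

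\section{Some auxiliary results}

On $\C^2$ consider the lattice $\LL=\OO^2$ and the forms
\[
B(z_1,z_2)=|z_1|^2-|z_2|^2,\qquad[z,z']=B(z+z')-B(z)-B(z').
\]
The dual of $\LL$ with respect to $[\cdot,\cdot]$ is $\LL^\sharp=\LL/\sqrt{-3}$.

\subsection{Unequal norms}
Let $c_q(h)$ be the Ramanujan sum, and put
\[
\mathfrak S(h)=\sum_{q\ge1}\frac{(3,q)}{q^2}c_q(h),\qquad N(g;U)=\#\{k\in\LL^\sharp:\ |gk|\le U\}.
\]
The following lemma is proved in \S\ref{sec:circle}. Its essential feature is the uniformity in $g$.

\begin{lem}\label{lem:circle}
Let $\sqrt R\le Y\le R$, let $g\in\mathrm{SO}(B)$ have norm $O(R)$, and let $\xi\in\C^2$. For a regular weight $\omega$ and an integer $0<|h|\le P^C$, put
\[
S=\sum_{z\in\LL,\ B(z)=h}\omega(gz/Y)\,e([\xi,z]).
\]
\begin{enumerate}
\item If $g=1$ and $\xi=0$, then
\[
S=\frac{\mathfrak S(h)}3\int\omega\Big(\frac{\sqrt n\,e^{i\theta}}Y,\frac{\sqrt{n-h}\,e^{i\theta'}}Y\Big)dn\,d\theta\,d\theta'+O(P^CY^{3/2}).
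\]
\item In general, for $Z\ge1$,
\[
S\ll P^CY^2\big(Z^{-1/2}N(g;P^C)+N'\big),
\]
where $N'$ is the number of pairs $(q,k)$ with $1\le q\le Z$, $k\in\LL^\sharp$ and $|g(k-q\xi)|\le Z^2/Y$.
\end{enumerate}
\end{lem}

\subsection{Equal norms}
Call $\gamma\in\OO$ \emph{admissible} if it is coprime to $\bar\gamma$. This means that $\gamma$ is divisible neither by $\sqrt{-3}$ nor by a rational prime $p\ne3$, so the admissible elements have density $c_0=9/(2\pi^2)$. If $|z_1|=|z_2|\ne0$, then extracting the greatest common divisor gives
\begin{equation}\label{factor}
z_1=\alpha\gamma,\qquad z_2=\epsilon\alpha\bar\gamma,
\end{equation}
with $\gamma$ admissible and $\epsilon$ a unit. Each pair has exactly six such representations.

\subsection{Boxes}\label{sec:boxes}
Given angles $s=(s_1,s_2)$, write $z_j=(a_j+ib_j)e^{is_j}$ with $a_j,b_j$ real. For $Q\ge1$ let $g_{Q,s}\in\mathrm{SO}(B)$ be the map that first takes $z_j$ to $a_j+ib_j$, and then divides $a_1+a_2$ by $Q$ and multiplies $a_1-a_2$ by $Q$. Thus
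\[
|g_{Q,s}z|\asymp Q^{-1}|a_1+a_2|+|b_1|+|b_2|+Q|a_1-a_2| .
\]

\begin{lem}\label{lem:mean}
For $1\le Q,U\le R$ we have $\int_{[0,2\pi]^2}N(g_{Q,s};U)\,ds\ll U^4R^{o(1)}$.
\end{lem}

\begin{proof}
If $|g_{Q,s}k|\le U$, then $B(k)\ll U^2$, $k\ll QU$, and $s_j$ is within $O(U/|k_j|)$ of $\arg k_j$ modulo $\pi$. There are $O(U^4)$ vectors with $k\ll U$. For larger $K$ there are $O(K^2U^2R^{o(1)})$ relevant vectors with $|k|\asymp K$. Each has $|k_1|\asymp|k_2|$, and so occurs for a set of $s$ of measure $O(U^2/K^2)$. Now sum over dyadic $K$.
\end{proof}

\section{The transitions: Proof of Proposition \ref{prop:trans}}\label{sec:trans}

We count the pairs $v\ne w$ in $\OO$ with $|v|^2\in[X,2X]$, with arguments in $\II_P$, and with
\begin{equation}\label{cond}
\rho h-A(|v|^2)\big(b(\arg v)-b(\arg w)\big)\in J,\qquad h=|v|^2-|w|^2 .
\end{equation}
Note that $h\ll HP^2$. The asymptotic formula we obtain is unchanged if the endpoints of $J$ move by $o(1)$, those of $[X,2X]$ move by $o(X)$, or $P$ is multiplied by a constant. By Lemma \ref{lem:split}, it therefore also holds for the count in the proposition.

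Let $\theta,\theta'$ be independent and uniform on $[0,\pi/6]$. The variable $b(\theta)$ has density $1/(\pi y\sqrt{y-1})$ on $(1,\infty)$ on the Neumann side, and density $1/(\pi\sqrt{y(1-y)})$ on $(0,1)$ on the Dirichlet side. Hence the density $\phi$ of $b(\theta)-b(\theta')$ satisfies
\begin{equation}\label{density}
\phi(y)\sim\frac{\nu}{\pi^2}\log\frac1{|y|}\quad(y\to0),\qquad\phi(y)\ll\min(|y|^{-1/2},|y|^{-3/2}),
\end{equation}
with $\nu=1$ on the Neumann side and $\nu=2$ on the Dirichlet side.

\subsection{Pairs from different clusters}
Consider the pairs with $h\ne0$. Approximate the indicators of $[1,2]$ and $J$ from above and below by fixed smooth functions $W$ and $\psi$ of compact support, and that of $\II_P$ by a regular function $\chi$. Apply Lemma \ref{lem:circle}(1) with $Y=R$ to each $h$. Since $\frac13(\pi/6)^2=\rho^2$, the smoothed count is
\begin{equation}\label{hsum}
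\rho^2\int W(n/X)\sum_{h\ne0}\mathfrak S(h)p_n(h)\,dn+O(P^CR^{3/2}),
\end{equation}
where
\[
p_n(h)=\mathbb E\Big[\chi(\theta)\chi(\theta')\,\psi\big(\rho h-A(n)(b(\theta)-b(\theta'))\big)\Big].
\]
The error term is $o(X)$ if $\delta$ is small.

For a fixed fraction $a/q$, Poisson summation gives
\[
\sum_he\Big(\frac{ah}q\Big)p_n(h)=\frac1\rho\sum_{y\in(\Z-a/q)/\rho}\widehat\psi(y)\,\big|\mathbb E\big[\chi(\theta)e(yA(n)b(\theta))\big]\big|^2 .
\]
Here $A(n)\to\infty$ and $\chi\to1$. By the Riemann--Lebesgue lemma the sum tends to $\rho^{-1}\int\psi$ if $a/q\in\Z$, and to zero otherwise. Also $p_n(0)\to0$.

The majorant in \eqref{density} is integrable and decreasing in $|y|$, so $\sum_{h\ne0,\,d\mid h}|p_n(h)|\ll1/d$ uniformly in $d$. Since $|c_q(h)|\le(q,h)$, the terms $q>q_0$ of $\mathfrak S$ contribute $O(q_0^{-1/2})$ to the sum over $h$. It follows that \eqref{hsum} is $\rho X\int W\int\psi+o(X)$. The pairs with $h\ne0$ thus contribute $|J|+o(1)$ to $\RR_X(J)$.

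\subsection{Pairs from the same cluster}
Let $\mathcal N_0$ be the number of pairs with $h=0$. Let $\KK$ be the set of $(n,\theta,\theta')$ such that $n\in[X,2X]$, both angles are at distance at least $1/P$ from $\frac\pi6\Z$, and $A(n)(b(\theta')-b(\theta))\in J$. In each angle, $\KK$ is invariant under the twelve symmetries of $\OO$. By \eqref{factor}, $144\mathcal N_0$ is therefore the number of $(\alpha,\gamma)$ with $\gamma$ admissible,
\[
\big(|\alpha\gamma|^2,\ \arg\alpha+\arg\gamma,\ \arg\alpha-\arg\gamma\big)\in\KK,\qquad\arg\alpha,\arg\gamma\notin\tfrac\pi6\Z .
\]
The last condition expresses that the two points are not related by a symmetry. Put
\[
\varpi(\varphi)=\frac1{2\pi}\int_X^{2X}\meas\{\theta\in[0,2\pi]:\ (n,\theta+\varphi,\theta-\varphi)\in\KK\}\,dn .
\]

When one of $\alpha,\gamma$ is fixed, the other ranges over a semialgebraic set of bounded complexity. By the Lipschitz principle \cite{Dav}, the number of lattice points in such a set of diameter $d$ is its area divided by the covolume, up to $O(1+d)$. So for $|\gamma|<\sqrt R$ the number of $\alpha$ is
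\[
12\rho\,|\gamma|^{-2}\varpi(\arg\gamma)+O(R/|\gamma|).
\]
If $|\gamma|\ge\sqrt R$, then $|\alpha|\le\sqrt{2R}$. For $|\alpha|\le\sqrt R$, M\"obius inversion shows that the number of $\gamma$ is
\[
12\rho c_0\,|\alpha|^{-2}\varpi(\arg\alpha)+O(R\log R/|\alpha|),
\]
and for the remaining $\alpha$ this is an upper bound. The error terms add up to $O(R^{3/2}\log R)$.

We sum the main terms over dyadic ranges $K<|z|\le2K$, where $z$ is $\gamma$ or $\alpha$. On both sides $|b(\theta+\varphi)-b(\theta-\varphi)|\ge|\sin6\theta\sin6\varphi|$, whence
\[
\varpi(\varphi)\ll X\,(H|\sin6\varphi|)^{-1/2}.
\]
A lattice point off the lines $\arg z\in\frac\pi6\Z$ is at distance $\gg1$ from them. Hence every dyadic range contributes $O(XH^{-1/2})$. This disposes of the ranges with $K\le H^2$ and of those with $K\asymp\sqrt R$.

For the other ranges, note that for fixed $n$ and $\theta$ the condition on $\varphi$ defines a bounded number of intervals. Counting lattice points in sectors, we may replace $\varpi$ by its mean value $\bar\varpi$, at a cost $O(X\log K/K)$. As $(12\rho)^2c_0=6$, we obtain
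\[
144\,\mathcal N_0=6\,\bar\varpi\,\big(\log X+O(\log H)\big)+o(X).
\]
The restriction to $\II_P$ changes probabilities by $O(1/P)=O(H^{-2})$. So by \eqref{density} and \eqref{defH},
\[
\bar\varpi\sim\frac{|J|\log H}{\pi^2}\int_X^{2X}\frac{\nu\,dn}{A(n)}\sim\frac{|J|X\log H}{\pi^2H}.
\]
In the last step we used that $t\to0$ or $t\to\infty$, so that one term dominates in \eqref{defH}. Since $1/(24\pi^2\rho)=\sqrt3/(4\pi^3)$,
\[
\frac{\mathcal N_0}{\rho X}=(1+o(1))\,|J|\,\frac{\sqrt3}{4\pi^3}\frac{\log X\log H}H+o(1).
\]
This proves Proposition \ref{prop:trans}. \qed

\section{Between the transitions: Proof of Proposition \ref{prop:bulk}}\label{sec:bulk}

In this section $t=\beta$ is constant, and $\zeta^{(n)}\ll_nP^n$ on $\II_{4P}$. Put
\[
F(z)=|z|f(\arg z).
\]
The Hessian of $F$ has rank at most one and trace $\kappa(\arg z)/|z|$. The Euclidean dual of $\OO$ is $\OO^*=(2i/\sqrt3)\OO$. It is similar to $\OO$, so Lemmas \ref{lem:circle} and \ref{lem:mean} and the factorization \eqref{factor} apply to $(\OO^*)^2$ after a fixed rotation and dilation.

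\subsection{The dual sum}

\begin{lem}\label{lem:dual}
The difference between the sum and the main term in Proposition \ref{prop:bulk} is $\operatorname{Re}\sum_{|h|\le P^C}S_h+O(X/P)$, where
\[
S_h=\sum_{k\in(\OO^*)^2,\ B(k)=4h/3}\omega_h(k/R)\,e\big(F(k_1)-F(k_2)\big).
\]
The $\omega_h$ are regular weights, and $\omega_h(k/R)$ vanishes unless $|k_1|,|k_2|\ge RP^{-C}$ and $(\arg k_1,\arg k_2)\in\GG_{2P}$.
\end{lem}

\begin{proof}
For $x\asymp R$ and $\theta\in\II_P$, the map \eqref{lattice} is a diffeomorphism onto its image, with Jacobian $x+O(P)$. Poisson summation over $\OO^2$ turns our sum into $\frac43\sum_kI(k)$, where
\[
I(k)=X\int\Phi_1\,e\Big(\ip{k_1}{x_1e^{i\theta_1}+\zeta(\theta_1)}-\ip{k_2}{x_2e^{i\theta_2}+\zeta(\theta_2)}\Big)dr\,d\tau\,d\theta_1d\theta_2 .
\]
Here $x_1=Rr$, $x_2=Rr+\tau/R$, and $\Phi_1=r^2\Phi\cdot(1+O(P/R))$ is regular. The term $k=0$ gives the main term.

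Suppose first that $|k|\ge RP^C$, and let $k_j$ be the larger component. Where $|\cos(\theta_j-\arg k_j)|\gg1$ we integrate by parts in $x_j$, and elsewhere in $\theta_j$. This shows that these terms are negligible in total.

Now let $0<|k|\le RP^C$. The $\theta_j$-derivative of the phase is
\[
\mp x_j|k_j|\sin(\theta_j-\arg k_j)+O(P|k_j|).
\]
If $k_j\ne0$, we may therefore restrict $\theta_j$ by a smooth cutoff, with negligible error, to within $P^C(R|k_j|)^{-1/2}$ of $\arg k_j$ modulo $\pi$. Then $\ip{k_j}{e^{i\theta_j}}=\pm|k_j|+O(P^C/R)$. Integration by parts in $r$ shows that $I(k)$ is negligible unless both components are nonzero, the two signs agree, and
\[
|k_1|-|k_2|\ll P^C/R .
\]
In particular $B(k)\ll P^C$. Since $I(-k)=\overline{I(k)}$, we may take both signs positive.

The size of the region of integration gives $I(k)\ll P^CR/|k|$. So the terms with $|k|\le RP^{-C'}$ contribute $O(X/P)$, if the absolute constant $C'$ is large enough. In the other terms we substitute $\theta_j=\arg k_j+y_j(R|k_j|)^{-1/2}$, with $y_j\ll P^C$. The phase becomes
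\[
F(k_1)-F(k_2)+Rr(|k_1|-|k_2|)+\text{a regular function of }(k/R,r,\tau,y_1,y_2).
\]
On $B(k)=4h/3$ the middle term equals $4hRr/(3|k_1|+3|k_2|)$, which is also regular. Integrating over $r,\tau,y_1,y_2$ and inserting smooth cutoffs in $|k_j|/R$ gives $\omega_h$.
\end{proof}

We will show that for each $|h|\le P^C$,
\begin{equation}\label{goal}
S_h\ll P^CXH^{-1/66}.
\end{equation}
This proves Proposition \ref{prop:bulk} when $\delta'$ is small enough.

\subsection{Orbits of different lengths}
Let $h\ne0$ and $Q=Y=\sqrt R$. Take a smooth $\chi$ of compact support with $\int\chi=1$, and insert in $S_h$ the identity
\[
1=Q^2\int\chi\big(Q(\arg k_1-s_1)\big)\chi\big(Q(\arg k_2-s_2)\big)\,ds .
\]
This gives $S_h=Q^2\int S_h(s)\,ds$, where only $s\in\II_{4P}^2$ occur.

Fix $s$, and write $k_j=(a_j+ib_j)e^{is_j}$ as in \S\ref{sec:boxes}. The terms of $S_h(s)$ satisfy $RP^{-C}\le a_j\le RP^C$ and $b_j\ll P^CY$. The equation $B(k)=4h/3$ then forces $a_1-a_2\ll P^C$, and we insert a redundant smooth cutoff to this effect. Thus $y=g_{Q,s}k/Y$ is $O(P^C)$.

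Since $F$ is homogeneous of degree one,
\[
F(k_j)=a_jf(s_j)+b_jf'(s_j)+\frac{b_j^2}{a_j}\,r_j\Big(\frac{b_j}{a_j}\Big),
\]
with $r_j$ regular. Because $Y^2=R$, the last term is a regular function of $y$, and so are all the cutoffs. Hence $S_h(s)$ is a sum of the type in Lemma \ref{lem:circle}, with $g=g_{Q,s}$ and with $\xi=\xi(s)\ll1$ defined by
\[
[\xi,k]=a_1f(s_1)+b_1f'(s_1)-a_2f(s_2)-b_2f'(s_2).
\]
By Lemmas \ref{lem:circle}(2) and \ref{lem:mean},
\begin{equation}\label{almost}
S_h\ll P^CX\Big(Z^{-1/2}+\int N'(s)\,ds\Big).
\end{equation}

If $(q,k)$ is counted by $N'(s)$, then $k-q\xi\ll QZ^2/Y=Z^2$. So $(q,k)$ belongs to a set of $O(Z^9)$ pairs that does not depend on $s$. The vector $z_s=(e^{is_1},e^{is_2})$ satisfies $g_{Q,s}z_s\ll1/Q$, and $g_{Q,s}$ preserves $[\cdot,\cdot]$. Hence $[k-q\xi,z_s]\ll Z^2/R$, and so
\[
f(s_1)-f(s_2)-[k,z_s]/q\ll Z^2/R .
\]
For fixed $q,k,s_2$ this says that $G(s_1)\ll Z^2/R$, where $G$ differs from $f$ by a trigonometric polynomial of degree at most one. In particular $G'''+G'=\kappa'$. In the variable $u=\tan(s_1/2)$ we have
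\[
\frac{d^3}{du^3}\big((1+u^2)G\big)=\frac{8\,\kappa'(s_1)}{(1+u^2)^2},
\]
which is $\gg H/(RP)$ in absolute value by Lemma \ref{lem:curv}.

If a function on an interval has third derivative at least $d_3$ in absolute value, then the set where the function is $O(d_0)$ has measure $O((d_0/d_3)^{1/3})$. Therefore
\[
\int N'(s)\,ds\ll Z^9(Z^2P/H)^{1/3}.
\]
Taking $Z=H^{1/33}$ in \eqref{almost} gives \eqref{goal}.

\subsection{Orbits of equal length}
For $h=0$ we use \eqref{factor}. If $|\gamma|<\sqrt R$, we fix $\epsilon,\gamma$ and sum over $z=\alpha$. Otherwise we fix $\epsilon,\alpha$, remove the admissibility of $\gamma$ by M\"obius inversion, and sum over $z=\gamma/d$. Here $d$ is a positive integer or $\sqrt{-3}$ times one. The terms with $|d|>R^{1/20}$ contribute $O(P^CXR^{-1/20})$ trivially.

In the remaining sums, $k_1=\ell z$ and $k_2$ is $\ell'z$ or $\ell'\bar z$, with $|\ell|=|\ell'|$ fixed. Put $M=R/|\ell|$. Then $MP^{-C}\le|z|\le MP^C$ and $M\ge R^{9/20}P^{-C}$. The phase $E(z)=F(k_1)-F(k_2)$ is homogeneous of degree one. Its Hessian has rank at most one and trace
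\[
\frac{|\ell|}{|z|}\big(\kappa(\arg k_1)-\kappa(\arg k_2)\big).
\]
The pair of arguments lies in $\GG_{2P}$. So by Lemma \ref{lem:curv} the Hessian has norm at least $P^{-C}HM^{-2}$, and the derivatives of $E$ of order $n=3,4$ are $O(P^CHM^{-n})$.

The Hessian is homogeneous of degree $-1$. By Euler's identity, the tensor of third derivatives has norm at least $P^{-C}HM^{-3}$. A binary cubic form is determined by its values on four fixed, pairwise non-parallel lattice vectors. We can thus cut the range of $z$ into squares of side $MP^{-C}$, on each of which the third derivative of $E$ along one of these four vectors lies between $P^{-C}HM^{-3}$ and $P^CHM^{-3}$ in absolute value.

Van der Corput's third derivative test \cite[Theorem 5.11]{Tit} states that if $d_3\le|E'''|\le Kd_3$ on an interval of length $M'\ge1$, then the sum of $e(E(n))$ over this interval is
\[
\ll K^{1/2}M'd_3^{1/6}+M'^{1/2}d_3^{-1/6}.
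\]
We apply it on lattice lines, removing the weight by partial summation. Since $H\ll R$, the sum over $z$ is
\[
\ll P^CM^2\big((H/M^3)^{1/6}+H^{-1/6}\big)\ll P^CM^2H^{-1/20}.
\]
The sum of $M^2$ over the fixed variables is $O(X\log R)$. This proves \eqref{goal} for $h=0$, and with it Proposition \ref{prop:bulk}. \qed

\section{Exceptional pairs: Proof of Proposition \ref{prop:exc}}

\subsection{The scaled problem}
Since $H\ge1$, we have $t\gg R^{-1/3}$. Consider a close pair with labels $v,w$, whose angles are within $1/R$ of $s_1,s_2\in(0,\pi/6]$. By \eqref{basic}, the coordinates of $z=(v-\zeta(s_1),w-\zeta(s_2))$ in \S\ref{sec:boxes} satisfy
\[
a_1=x+O(1/R),\qquad a_2=x'+O(1/R),\qquad b_1,b_2\ll1 .
\]
As $x-x'\ll1/R$, we get $g_{R,s}z\ll1$. Two such pairs differ by a lattice vector $k$ with $g_{R,s}k\ll1$. Hence the number of close pairs with angles in a set $\mathcal E$ is
\begin{equation}\label{cover}
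\ll X\sum_{k\in\LL}\meas\{s\in\mathcal E^+:\ g_{R,s}k\ll1\},
\end{equation}
where $\mathcal E^+$ is the $O(1/R)$-neighbourhood of $\mathcal E$. As in Lemma \ref{lem:mean}, only vectors with $B(k)\ll1$ and $k\ll R$ occur. For the two sets $\mathcal E$ below, $k=0$ contributes $O(1/P)$ to the sum, and a vector with $|k|\asymp K$ contributes $O(K^{-1}\min(P^{-1},K^{-1}))$. A dyadic range is therefore acceptable if it contains $O(K(1+K/P)R^{o(1)})$ relevant vectors.

First let $\mathcal E$ be the set where $\theta\notin\II_P$. Then $k_1$ lies within $O(1+K/P)$ of one of two fixed lines, and it determines $k_2$ up to $R^{o(1)}$ choices. This is acceptable. The case $\theta'\notin\II_P$ is symmetric.

Next let $\mathcal E$ be the set where $R^{-3/4}\le|\theta-\theta'|\le1/P$. Then $l=k_1-k_2$ satisfies $l\ll1+K/P$ and $\ip l{k_1+k_2}\ll1$. If $l$ is $d\ge1$ times a primitive lattice vector, this leaves $O(Kd/|l|)$ choices for $k_1+k_2$. The total over $l\ne0$ is $O(K(1+K/P)\log R)$, which is acceptable.

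If $l=0$, fix $y=|s_1-s_2|\gg R^{-3/4}$. The conditions $b_j\ll1$ force $K\ll1/y$. The condition $a_1-a_2\ll1/R$ confines $s_1+s_2$ to a set of measure $O(1/(KRy))$. Summing over $k_1$ gives $O(1/(Ry^2))$, whose integral over $y$ is $O(R^{-1/4})=O(1/P)$.

It remains to count the pairs with $v\ne w$ and $|\theta-\theta'|\le R^{-3/4}$. Here $l=w-v\ll R^{1/4}$, and by \eqref{basic} and \eqref{norm},
\[
\ip{2v+l}{l}=|w|^2-|v|^2\ll1+R|\theta-\theta'|\ll|l| .
\]
For each $l$ the label $v$ lies in a strip of bounded width. So there are $O(R^{3/2})$ such pairs, and (1) is proved.

\subsection{The constant problem}
By \eqref{CS} we may treat the two ends of $[0,\pi/6]$ separately. Near $\pi/6$, and also near $0$ on the Dirichlet side, Lemma \ref{lem:split} gives $|v|^2-|w|^2\ll H$. There are $O(X/P)$ choices for $v$, and then $O(HX^{o(1)})$ choices for $w$.

Near $0$ on the Neumann side, write $v=n+me^{i\pi/3}$ and $w=n'+m'e^{i\pi/3}$, with $0\le m,m'\ll R/P$. The function $V(y)=|y|\arctan(\sigma/|y|)$ has Lipschitz constant at most $\pi/2$, and $V(y)=\sigma+O(H)$ for $|y|\asymp R$. Since $xu_j=\frac{\sqrt3}2m_j+O(1)$, formula \eqref{norm} gives
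\[
\lambda=\frac{(2n+m)^2+3m^2}4+\frac{2\sqrt3}\pi\Big(V\Big(\frac{\sqrt3}2m\Big)+2\sigma\Big)+O(H).
\]
For given $m,m'$, the integer $(2n+m)^2-(2n'+m')^2$ therefore takes $O(H)$ values. Each nonzero value leaves $X^{o(1)}$ choices of $n,n'$, for a total of $O(X^{1+o(1)}H/P^2)$.

If the value is zero, then $m^2-m'^2\ll|m-m'|+H$. So either $m=m'$ or $m,m'\ll H$, and there are $O(X/P+RH^2)$ such pairs. This proves (2). \qed

\section{Proof of Lemma \ref{lem:circle}}\label{sec:circle}

We use Kloosterman's form of the circle method, see \cite[Chapter 20]{IK}. Detect the equation $B(z)=h$ by an integral over the unit interval, and apply the Farey dissection of order $\lfloor Y\rfloor$. Write the points of the arc around $a/q$ as $a/q+\vartheta$. For given $q$ and $\vartheta$, the numerators $a$ whose arc contains $a/q+\vartheta$ are those whose inverse $\bar a$ lies in a certain interval modulo $q$. All $a$ occur if $|\vartheta|<1/(2qY)$, and none if $|\vartheta|>1/(qY)$.

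Poisson summation in the residue classes modulo $q\LL$ gives
\[
\sum_{z\in\LL}\omega\Big(\frac{gz}Y\Big)e\Big(\Big(\frac aq+\vartheta\Big)B(z)+[\xi,z]\Big)=\frac4{3q^4}\sum_{k\in\LL^\sharp}G(a,q,k)\,I\Big(\vartheta,g\Big(\xi-\frac kq\Big)\Big),
\]
where
\begin{align*}
G(a,q,k)&=\sum_{z\in\LL/q\LL}e\Big(\frac{aB(z)+[k,z]}q\Big),\\
I(\vartheta,u)&=Y^4\int\omega(y)\,e\big(\vartheta Y^2B(y)+Y[u,y]\big)\,dy .
\end{align*}

\subsection{The Gauss sums}
If $z\in\LL\cap q\LL^\sharp$, then $q$ divides both $2B(z)$ and $3B(z)$, and hence $B(z)$. Translating by such $z$ shows that $G(a,q,k)=0$ unless $k\equiv l\bmod q\LL^\sharp$ for some $l\in\LL$. In that case, translating by $\bar al$ gives
\[
G(a,q,k)=e\Big(-\frac{\bar aB(l)}q\Big)\Big|\sum_{v\in\OO/q\OO}e\Big(\frac{a|v|^2}q\Big)\Big|^2=(3,q)\,q^2\,e\Big(-\frac{\bar aB(l)}q\Big).
\]
The sum over $a$ is thus a sum of $e(-(ah+\bar aB(l))/q)$ with $\bar a$ in an interval. By completion and Weil's bound it is $O(q^{1/2+o(1)}(q,h)^{1/2})=O(P^Cq^{1/2})$.

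\subsection{The integrals}
The Fourier transform of $e(\vartheta Y^2B(y))$ has constant modulus $\asymp(|\vartheta|Y^2)^{-2}$, and $\|\widehat\omega\|_1\ll P^C$. Hence
\begin{equation}\label{intbound}
I(\vartheta,u)\ll P^CY^4(1+|\vartheta|Y^2)^{-2}.
\end{equation}
By integration by parts, the terms with $Y|u|\ge P^C(1+|\vartheta|Y^2)$ are negligible in total. Since $|\vartheta|\le1/(qY)$, we are left with those $k$ for which $|g(k-q\xi)|\le P^C$. For each of them, the integral of \eqref{intbound} over the remaining $\vartheta$ is $O(P^CY^2(1+Y|u|)^{-1})$. Up to a negligible error, we conclude that
\begin{equation}\label{master}
S\ll P^CY^2\sum_{q\le Y}q^{-3/2}\sum_{\substack{k\in\LL^\sharp\\|g(k-q\xi)|\le P^C}}\Big(1+\frac Yq|g(k-q\xi)|\Big)^{-1}.
\end{equation}

\subsection{Conclusion}
Taking differences shows that the inner sum in \eqref{master} has at most $N(g;2P^C)$ terms. So the moduli $q>Z$ contribute $O(Z^{-1/2}N(g;2P^C))$ to the double sum. For $q\le Z$, each term of the inner sum is at most $1/Z$, unless $(q,k)$ is counted by $N'$. This proves (2).

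Now let $g=1$ and $\xi=0$. By \eqref{master}, the terms with $k\ne0$ contribute $O(P^CY^{3/2})$. In the terms with $k=0$, the range $|\vartheta|\ge1/(2qY)$ contributes the same amount, by \eqref{intbound}. In the complementary range the sum over $a$ is complete and equals $c_q(h)$. We may extend the integral to all $\vartheta$, and the sum to all $q$, within the same error. By Fourier inversion and polar coordinates,
\[
\frac43\int I(\vartheta,0)e(-\vartheta h)\,d\vartheta=\frac13\int\omega\Big(\frac{\sqrt n\,e^{i\theta}}Y,\frac{\sqrt{n-h}\,e^{i\theta'}}Y\Big)dn\,d\theta\,d\theta',
\]
and (1) follows. \qed

\end{document}
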